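# Constant-Factor Strategyproof Facility Location for Any Number of Facilities in Any Metric Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$ and every metric space, we give a randomized mechanism without money that opens at most $k$ facilities, is strategyproof in expectation, and approximates the optimal social cost within a factor depending only on $k$. This answers a question of Lu, Sun, Wang and Zhu (2010). Such a guarantee was previously known only for $k\le2$ in general metrics and for $k\le3$ on the line. We also treat the outlier model of Deligkas, Eiben, Klumper, Schäfer and Tsikiridis. With several facilities, an exact outlier budget generally admits no finite ratio, while a relaxed budget admits a guarantee independent of the number of agents.

## 1. Introduction

There are $n$ agents with private locations $x_1,\dots,x_n$ in a metric space $(X,d)$. A *mechanism* maps their reports to a random nonempty set $Y\subseteq X$ of at most $k$ facilities. Agent $i$ has cost $d(x_i,Y)$, her distance to the nearest facility. There are no payments.

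A mechanism is *strategyproof* (in expectation) if no agent can lower her expected cost by misreporting, whatever the others report. It has *ratio* $\alpha$ if, on every truthful profile,
$$\mathbb E\sum_i d(x_i,Y)\le \alpha\cdot \mathrm{OPT},\qquad \mathrm{OPT}=\inf_{|O|\le k}\sum_i d(x_i,O).$$

This is the founding problem of approximate mechanism design without money [12]. Lu, Sun, Wang and Zhu [9] asked whether a ratio independent of $n$ is possible for three or more facilities. Procaccia and Tennenholtz [12] also single out the case $k\ge3$ as open.

### Previous results

- **Two facilities.** The Proportional mechanism has ratio 4 in every metric space [9]. Ma and Peng [10] obtained $11/3$ in Ptolemaic spaces, and Jia [8] obtained about $3.519$ on the line.
- **Three facilities on the line.** In August 2026, Aziz, Mackenzie and Suzuki [1] obtained ratio 8 and Jia [8] obtained ratio 6. Both papers prove that their mechanisms are manipulable for every $k\ge4$.
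- **Four or more facilities on the line.** The best known ratio is $n$, achieved by the Equal Cost mechanism of Fotakis and Tzamos [7].
- **Three or more facilities in general metrics.** To our knowledge, no finite ratio was known, even one depending on $n$, outside special cases such as $n=k+1$ [4].

For $k\ge3$, deterministic anonymous strategyproof mechanisms have unbounded ratio, even on the line [6]. Ratio $4k$ is achievable in the different *winner-imposing* model, where an agent can be forced to use a facility opened at her report [5].

### New results

**Theorem 1.** *For every $k\ge2$ and every metric space, there is an anonymous strategyproof mechanism that always opens at most $k$ facilities, all at reported locations, and has ratio at most*
$$C_k=4k^3(40k)^k .$$

The mechanism is explicit and uses $n^{O(k)}$ arithmetic operations. The constant is large and does not improve the known constants for $k=2$, or for $k=3$ on the line. What the theorem shows is that strategyproofness never forces the ratio to grow with the population.

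Deligkas et al. [3] studied one facility on the line when the $z$ largest costs are omitted from the objective. Section 6 considers their objective for every $k$. It proves an impossibility theorem, which includes the randomized impossibility they conjectured, and a positive result for a relaxed outlier budget.

### Idea of the proof

Each agent receives a random mark in $(0,1)$. She gets a facility if her distance to the agents with smaller marks is large compared with her mark times a *price*. The price is computed from weighted packings of the reports.

Adding an agent can only shrink these distances and raise the price. Thus no report can cause a facility to open at someone else's location. The remaining danger is that a truthful report closes a facility the agent would like to use, and that a lie avoids this. We show that the gain from such a lie is at most what the agent loses by displacing her own potential facility.

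Opening facilities in random order according to distance goes back to Meyerson [11]. Using the smallest random mark in a set to estimate its size is an idea of Cohen [2]. The trade-off between a higher chance of selection and a displaced facility also underlies [5, 9]. The price and its analysis are the new ingredients.

## 2. The mechanism

Fix $k\ge2$ and put
$$K=40k,\qquad b=K/4=10k,\qquad B=bK^k .$$
Inside distances we identify an agent with her report.

Draw independent uniform *marks* $u_1,\dots,u_n\in(0,1)$. We ignore the null event that two marks coincide. Agent $i$ is *earlier* than agent $l$ if $u_i<u_l$. For $t>0$ define
$$A_t=\{i:u_i\le t\},\qquad \omega_i(t)=\begin{cases}u_i&\text{if }u_i\le t,\\ Bu_i&\text{if }u_i>t.\end{cases}$$
For $j\ge2$ let
$$\pi_j(t)=\max_{|P|=j}\ \min_{\substack{i,l\in P\\ i\ne l}}\ \frac{d(i,l)}{\omega_i(t)+\omega_l(t)},$$
where $P$ ranges over all sets of $j$ agents. Put $\pi_j(t)=0$ if $n<j$. The *price* is
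$$q(t)=\min_{2\le j\le k}K^j\pi_j(t).$$

> **Mechanism.** Agent $w$ is *rejected at $t$* if $t$ is the mark of an earlier agent and
> $$d(w,A_t)\le (u_w-t/2)\,q(t).\tag{1}$$
> An agent who is not rejected at any $t$ is *accepted*. Open a facility at the report of every accepted agent.

The earliest agent is always accepted. If exactly $k$ facilities are required, the unused ones can be placed on top of open ones.

Two monotonicity properties follow directly from the definitions.

- **(M1)** The functions $\pi_j(t)$ and $q(t)$ are nondecreasing in $t$.
- **(M2)** Adding an agent, with the other marks fixed, can only enlarge $A_t$ and increase $q(t)$. Hence every rejected agent stays rejected.

For an agent $w$ other than the earliest, let $D_w$ be her distance to the nearest earlier agent.

## 3. Structure of the outcome

The lemmas of this section hold for all reports and all distinct marks.

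**Lemma 2.** *At most $k$ agents are accepted.*

*Proof.* Suppose that $w_0,\dots,w_k$ are accepted, listed by increasing mark. Put $v_l=D_{w_l}/u_{w_l}$ for $1\le l\le k$. Choose $i\in\{1,\dots,k\}$ minimizing $v_i/K^i$, so that
$$v_l\ge K^{l-i}v_i\qquad(1\le l\le k).$$
Let $t$ be the largest mark below $u_{w_i}$. For $2\le j\le k$ consider the $j$-element set
$$P_j=\begin{cases}\{w_{i-j},\dots,w_{i-1}\}&\text{if }j\le i,\\ \{w_0,\dots,w_{i-1}\}\cup\{w_{k-j+i+1},\dots,w_k\}&\text{if }j>i.\end{cases}$$

Take a pair in $P_j$ and let $w_l$ be its later member. The distance of the pair is at least $v_lu_{w_l}$, and its total weight is at most $2\omega_{w_l}(t)$. We bound the quotient of these two quantities.

- If $l<i$, then $l-i\ge1-j$. The quotient is at least $v_l/2\ge K^{1-j}v_i/2\ge2K^{-j}v_i$.
- If $l>i$, then $l-i\ge k+1-j$. The quotient is at least $v_l/(2B)\ge K^{k+1-j}v_i/(2B)=2K^{-j}v_i$.

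Hence $q(t)\ge2v_i$, and
$$d(w_i,A_t)=v_iu_{w_i}\le(u_{w_i}-t/2)\,q(t).$$
So $w_i$ is rejected, a contradiction. ∎

The next lemma says that a rejected agent extends each packing by one point.

**Lemma 3.** *If $w$ is rejected, then*
$$D_w\le \frac{2}{K}\,u_w\,q(u_w)\qquad\text{and}\qquad D_w\le 2K^k\,u_w\,\pi_{k+1}(u_w).$$

*Proof.* Assume $D:=D_w>0$ and put $v=D/u_w$. Both claims follow from
$$\pi_{j+1}(u_w)\ge \tfrac12vK^{-j}\qquad(1\le j\le k).\tag{2}$$

Let $t$ be the largest mark below $u_w$. By (1) and (M1), $v\le q(t)$. Fix $j$ and define radii
$$\rho_i=vK^{-j}\omega_i(t),\qquad \rho_i'=\tfrac12vK^{-j}\omega_i(u_w)\le\rho_i/2.$$
If $u_i\le u_w$, then $\rho_i'\le D/2$. If $u_i\ge u_w$, then $\rho_i\ge bD\ge5D$.

Since $v\le q(t)$, there is a set $P$ of $j$ agents with $d(i,l)\ge\rho_i+\rho_l$ for all distinct $i,l\in P$. (For $j=1$, take any agent.) To prove (2), we find $j+1$ agents with the same property for the radii $\rho'$.

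*Case 1: some $l\in P$ has $u_l\ge u_w$ and $d(l,w)\le\rho_l-2D$.* Let $a$ be an earlier agent nearest to $w$. Both $w$ and $a$ lie within $\rho_l-D$ of $l$. Each is therefore at distance at least $\rho_i+D$ from every $i\in P\setminus\{l\}$, and in particular neither belongs to $P\setminus\{l\}$. Also $d(w,a)=D\ge\rho'_w+\rho'_a$. So $(P\setminus\{l\})\cup\{w,a\}$ works.

*Case 2: there is no such $l$.* Then $w\notin P$, since otherwise $l=w$ would qualify. For $l\in P$ later than $w$,
$$d(l,w)>\rho_l-2D\ge\rho_l/2+D/2\ge\rho'_l+\rho'_w .$$
For $l\in P$ earlier than $w$, we have $d(l,w)\ge D\ge\rho'_l+\rho'_w$. So $P\cup\{w\}$ works. ∎

**Lemma 4.** *For every agent $a$ there is an accepted agent $f$ with $u_f\le u_a$ such that*
$$d(a,f)\le \tfrac1{10}\,u_a\,q(u_a)\qquad\text{and}\qquad d(a,f)\le4kK^k\,u_a\,\pi_{k+1}(u_a).$$

*Proof.* Start at $a$. As long as the current agent is rejected, move to a nearest earlier agent. This walk stays in $A_{u_a}$ and ends at an accepted agent $f$. By Lemma 3 and (M1), each step has length at most $\eta$, for either of the choices
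$$\eta=2u_aq(u_a)/K\qquad\text{or}\qquad \eta=2K^ku_a\pi_{k+1}(u_a).$$
It suffices to show that $d(a,f)\le2k\eta$ for both choices. This is clear if $\eta=0$.

Suppose that $\eta>0$ and $d(a,f)>2k\eta$. For $r=0,\dots,k$, take the first agent of the walk at distance at least $2r\eta$ from $a$. Her distance from $a$ is less than $(2r+1)\eta$. These $k+1$ agents are pairwise more than $\eta$ apart, and their weights $\omega_i(u_a)$ are at most $u_a$. Thus
$$\pi_j(u_a)>\eta/(2u_a)\qquad(2\le j\le k+1).$$
For the first choice of $\eta$ this gives $q(u_a)>Kq(u_a)$. For the second it gives $\pi_{k+1}(u_a)>K^k\pi_{k+1}(u_a)$. Both are impossible. ∎

## 4. The approximation ratio

Fix any set $O$ of at most $k$ centers and assign each agent to a nearest center. This partitions the agents into at most $k$ nonempty clusters. Put
$$e_i=d(x_i,O),\qquad S=\sum_ie_i,\qquad \mu=\max_i e_i/u_i .$$
Among any $k+1$ agents, two share a center. Such a pair satisfies $d(i,l)\le e_i+e_l\le\mu(u_i+u_l)$. Hence $\pi_{k+1}(t)\le\mu$ for all $t$.

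Consider a cluster $C$ with $m$ agents and center $o$. Let $a$ be its earliest agent, let $f$ be given by Lemma 4, and let $o_f$ be the center of $f$. Since $e_a,e_f\le\mu u_a$,
$$d(o,o_f)\le e_a+d(a,f)+e_f\le M\mu u_a,\qquad M:=2+4kK^k .$$
Each $i\in C$ has cost at most $e_i+d(o,o_f)+e_f$. The total cost of $C$ is therefore at most
$$Z_C:=\sum_{i\in C}e_i+m\sum_{i}e_i\,\mathbf 1[u_i\le u_a]+m\sum_{o'\in O\setminus\{o\}}d(o,o')\,\mathbf 1[d(o,o')\le M\mu u_a].\tag{3}$$

For every agent $i$ we have $\Pr[u_i\le u_a]\le1/m$. So the second term has expectation at most $S$.

For the third term, let $U_i$ be the smallest mark in $C\setminus\{i\}$, with $U_i=1$ if this set is empty. Then $U_i\ge u_a$, the variable $U_i$ is independent of $u_i$, and $\mathbb EU_i\le1/m$. For $r>0$ it follows that
$$\Pr[M\mu u_a\ge r]\le\sum_i\Pr\Big[u_i\le \frac{Me_iU_i}{r}\Big]\le\frac{MS}{mr}.$$
So the third term has expectation at most $(k-1)MS$. Summing over the clusters,
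$$\mathbb E\sum_CZ_C\le\big(1+k+k(k-1)M\big)S\le4k^3K^kS=C_kS.\tag{4}$$
Taking the infimum over $O$ proves the ratio in Theorem 1.

## 5. Strategyproofness

The case $n=1$ is trivial, so let $n\ge2$. Fix an agent $*$ with true location $x$, and a false report $y$ with $\delta=d(x,y)>0$. Fix the reports **and the marks** of all other agents. We show that the lie does not help on average over the mark of $*$ alone. Marks of $*$ are always taken to be different from the finitely many other marks.

In this section, $A_t$ and $q(t)$ refer to the instance *without* $*$, and $F$ is the set of agents accepted in that instance. Let $I(p,u)$ be the instance in which $*$ reports $p$ and has mark $u$. Let $q_{p,u}$ be its price function.

By (M2), $q_{p,u}\ge q$, and every agent other than $*$ who is accepted in $I(p,u)$ belongs to $F$. For $t<u$, the agents of $I(p,u)$ with marks at most $t$ are exactly those in $A_t$.

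### 5.1 How one agent affects the price

**Lemma 5.** *Let $t<u$ and $\lambda=q_{p,u}(t)$.*

*(a) If $d(p,A_t)\le u\lambda$, then $q(t)=\lambda$.*

*(b) If an agent $a$ with $u_a<u$ satisfies $d(p,a)\le b\lambda(u-u_a)$, then $q(t)=\lambda$.*

*(c) If $0<u'\le u$ and $d(p,p')\le b\lambda(u-u')$, then $q_{p',u'}(t)\ge\lambda$.*

*Proof.* Assume $\lambda>0$, since otherwise all three claims are trivial. For each $2\le j\le k$, the instance $I(p,u)$ has a set $P_j$ of $j$ agents whose pairs satisfy
$$d(i,l)\ge\lambda K^{-j}\big(\omega_i(t)+\omega_l(t)\big).$$
Suppose $*\in P_j$. Her weight is $Bu$. Replace her by a point $p'$ with a weight $\omega'\in(0,Bu]$ such that
$$d(p,p')\le\lambda K^{-k}(Bu-\omega').\tag{5}$$
By the triangle inequality, every other $i\in P_j$ satisfies
$$d(p',i)\ge\lambda K^{-j}\big(\omega'+\omega_i(t)\big)>0.$$
So the pair inequalities survive, and $p'$ is distinct from the other members of $P_j$.

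For (a), replace $*$ by a member of $A_t$ nearest to $p$. Her weight is less than $u$, and $K^{-k}(B-1)\ge1$, so (5) holds. For (b), replace $*$ by $a$, whose weight is at most $Bu_a$. In both cases we obtain $q(t)\ge\lambda$, and hence equality. For (c), use the report $p'$ with mark $u'$, whose weight is at most $Bu'$. ∎

By part (a), $*$ cannot cause her own rejection by raising the price. That is,
$$*\text{ is rejected in }I(p,u)\iff d(p,A_t)\le(u-t/2)\,q(t)\ \text{ for some mark }t<u.\tag{6}$$

### 5.2 The cost of telling the truth

Let $h(u)$ be the cost of $*$ in $I(x,u)$, and let $T=\int_0^1h(u)\,du$.

Take $p=x$ in (6). For each mark $t$, the real numbers $u>t$ satisfying the inequality form a half-line or the empty set. Let $\theta$ be the smallest left endpoint of these half-lines, or $\infty$ if there are none. The truthful agent is accepted for $u<\theta$ and rejected for $u>\theta$. If $\theta\ge1$, then $T=0$ and we are done.

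So assume $\theta<1$. Let $s$ be a mark whose half-line has endpoint $\theta$, and put
$$\lambda=q(s),\qquad \Delta=d(x,A_s).$$
Then
$$s\le\theta,\qquad \Delta\le\lambda(\theta-s/2).\tag{7}$$

For $u>\theta$, Lemma 5(a) gives $q_{x,u}(s)=\lambda$. Apply Lemma 4 in $I(x,u)$ to a member of $A_s$ nearest to $x$. This yields
$$h(u)\le\Delta+s\lambda/10\le R:=\lambda(\theta-2s/5)\qquad(u>\theta).\tag{8}$$
If $\lambda=0$, then again $T=0$. So assume $\lambda>0$.

Let $r_1<\dots<r_J$ be the distinct values of $d(x,w)$, for $w\in F$, that are at most $R$. For $u>\theta$, the cost $h(u)$ is one of these values. Together with Lemma 2, this gives $1\le J\le k$. Write $c=r_1=d(x,F)$. For $2\le j\le J$ define
$$g_j=r_j-r_{j-1},\qquad \sigma_j=\frac{2s}{b\,g_j},\qquad \beta_j=\sup\big(\{\theta\}\cup\{u\in(\theta,1):h(u)\ge r_j\}\big).$$
From now on, $j$ ranges over $2,\dots,J$. We have
$$\sum_jg_j\le R-c,\qquad \sum_jg_j\sigma_j\le\frac{2ks}{b}=\frac s5,\tag{9}$$
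and
$$T\le c(1-\theta)+\sum_jg_j(\beta_j-\theta).\tag{10}$$

The sum in (10) accounts for the harm that $*$ does to herself by closing facilities of $F$. The next lemma is the key step. It shows that any other report closes the same earlier facilities, after a controlled decrease of the mark.

**Lemma 6.** *Suppose that $u>\theta$ and $h(u)\ge r_j$. Let $p\in X$ and $0<u'\le u-\sigma_jd(x,p)$. Then every $w\in F$ with $u_w<u$ and $d(x,w)<r_j$ is rejected in $I(p,u')$.*

*Proof.* Since $h(u)\ge r_j$, agent $w$ is rejected in $I(x,u)$ at some mark $t<u_w$. Put $\lambda'=q_{x,u}(t)$. Then
$$d(w,A_t)\le(u_w-t/2)\lambda'.\tag{11}$$
As $w\in F$, we must have $\lambda'>q(t)$.

We first show that $u_w\le2s$. Suppose instead that $u_w>2s$. If $t\ge s$, then $\lambda'>q(t)\ge\lambda$. If $t<s$, then (11) and $w\in F$ give
$$u_w\lambda'\ge d(w,A_t)\ge d(w,A_s)>(u_w-s/2)\lambda\ge u_w\lambda/2.$$
In both cases $\lambda'\ge\lambda/2$. Let $a\in A_s$ be nearest to $x$. Since $u_a\le s<u/2$,
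$$d(x,a)=\Delta\le u\lambda\le2u\lambda'\le4\lambda'(u-u_a).$$
Lemma 5(b) now gives $\lambda'=q(t)$, a contradiction. So $u_w\le2s$.

Next apply Lemma 4 in $I(x,u)$ to a member of $A_t$ nearest to $w$. Using (11) and $d(x,w)\le r_{j-1}$, we get
$$r_j\le h(u)\le r_{j-1}+(u_w-t/2)\lambda'+t\lambda'/10\le r_{j-1}+2s\lambda'.$$
Thus $b\lambda'\sigma_j\ge1$, and so $d(x,p)\le b\lambda'(u-u')$. Lemma 5(c) gives $q_{p,u'}(t)\ge\lambda'$. By (11), $w$ is rejected at $t$ in $I(p,u')$. ∎

**Lemma 7.** $\beta_j-\theta\le c/\lambda+\sigma_jc$.

*Proof.* Choose $w\in F$ with $d(x,w)=c$, and let $p$ be her report. We claim that $u_w\le\theta+c/\lambda$. This is clear if $u_w\le s$. Otherwise it follows from
$$(u_w-s/2)\lambda<d(w,A_s)\le c+\Delta\le c+\lambda(\theta-s/2).$$

Suppose that $h(u)\ge r_j$ for some $u>\theta+c/\lambda+\sigma_jc$. Choose $u'$ with $u_w<u'<u-\sigma_jc$. By Lemma 6, $w$ is rejected in $I(p,u')$.

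On the other hand, Lemma 5(b) with $a=w$ shows that $q_{p,u'}(t)=q(t)$ for every $t<u_w$. So $w$ faces the same tests as in the instance without $*$, and she is accepted. This is a contradiction. ∎

### 5.3 The cost of lying

Let $\ell(u)$ be the cost of $*$ in $I(y,u)$, measured from her true location $x$. Let $L=\int_0^1\ell(u)\,du$. Every facility is at $y$ or at a member of $F$, so
$$\ell(u)\ge\min(\delta,c)\qquad\text{for all }u.\tag{12}$$
Put $\theta^+=\theta+\delta/\lambda$.

**Lemma 8.** *If $u'>\theta^+$, then $\ell(u')\ge c$. If in addition $r_j>3\delta/2$ and $u'<\beta_j-\sigma_j\delta$, then $\ell(u')\ge r_j$.*

*Proof.* By (7), $d(y,A_s)\le\Delta+\delta\le\lambda(u'-s/2)$. So $*$ is rejected in $I(y,u')$, and all accepted agents belong to $F$. This proves the first claim.

For the second, the definition of $\beta_j$ provides $u>u'+\sigma_j\delta$ with $h(u)\ge r_j$. By Lemma 6, every agent accepted in $I(y,u')$ with mark below $u$ is at distance at least $r_j$ from $x$.

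Suppose that some accepted agent $w$ has $d(x,w)<r_j$. Then $u_w>u>u'$. She is not rejected at the mark $u'$ of $*$, so
$$d(y,w)>(u_w-u'/2)\,q_{y,u'}(u')\ge\tfrac12u'q_{y,u'}(u').$$
Lemma 4, applied to the rejected agent $*$, gives an accepted agent $f$ with $u_f<u'$ and
$$d(y,f)\le\tfrac1{10}u'q_{y,u'}(u')\le\tfrac15d(y,w).$$
Since $u_f<u$, we obtain
$$r_j\le d(x,f)\le\delta+(\delta+r_j)/5 .$$
This gives $r_j\le3\delta/2$, a contradiction. ∎

### 5.4 Comparing the two costs

**Case $\delta\ge c$.** By (12), $L\ge c$. By Lemma 7 and (8)–(10),
$$T\le c(1-\theta)+c\,(R/\lambda+s/5)=c\,(1-s/5)\le L .$$

**Case $\delta<c$.** Call $j$ *far* if $r_j>3\delta/2$, and *near* otherwise. By (12) and Lemma 8,
$$\ell(u)\ge\delta+(c-\delta)\,\mathbf 1[u>\theta^+]+\sum_{j\text{ far}}g_j\,\mathbf 1[\theta^+<u<\beta_j-\sigma_j\delta].$$
Integrating over $(0,1)$ gives
$$L\ge\delta+(c-\delta)(1-\theta^+)+\sum_{j\text{ far}}g_j(\beta_j-\sigma_j\delta-\theta^+).$$
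This also holds when one of the intervals is empty, because the corresponding term is then nonpositive. Subtract (10), and use Lemma 7 for the near indices:
$$L-T\ge\delta\theta-\frac{\delta}{\lambda}\Big(c-\delta+\sum_jg_j\Big)-\frac{c-\delta}{\lambda}\sum_{j\text{ near}}g_j-\delta\sum_{j\text{ far}}g_j\sigma_j-c\sum_{j\text{ near}}g_j\sigma_j .$$

If a near index exists, then $c\le3\delta/2$ and $\sum_{j\text{ near}}g_j\le3\delta/2-c\le\delta/2$. If none exists, the near sums vanish. In either case, (9) and the definition of $R$ give
$$L-T\ge\delta\theta-\frac{\delta(R-\delta)}{\lambda}-\frac{\delta^2}{4\lambda}-\frac{3\delta}{2}\cdot\frac s5=\frac{\delta s}{10}+\frac{3\delta^2}{4\lambda}>0 .$$

Thus $L\ge T$ in both cases. Averaging over the other agents' marks proves strategyproofness. Together with Lemma 2 and Section 4, this proves Theorem 1. ∎

## 6. Outliers

Following [3], let $\mathrm{SC}_z(Y)$ be the sum of the agents' costs after the $z$ largest are omitted, and let $\mathrm{OPT}_z=\inf_{|Y|\le k}\mathrm{SC}_z(Y)$. Every agent still wants to minimize her own distance.

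For one facility and $n/2\le z\le n-2$, Deligkas et al. [3] prove that no deterministic strategyproof mechanism has a finite ratio. They conjecture the same for randomized mechanisms. We confirm this, and show that with several facilities two outliers already suffice.

**Theorem 9.** *On the line, no strategyproof mechanism has a finite ratio for $\mathrm{SC}_z$ in either of these cases:*

1. *$k=1$ and $n/2\le z\le n-2$;*
2. *$k\ge2$, $z\ge2$ and $n\ge z+2k$.*

*Proof.* Put $m=n-z$ in the first case and $m=2$ in the second, so that $2\le m\le z$. Form $k+1$ groups with $n-z+m$ agents in total, such that each group has at least $m$ agents and at least two groups have exactly $m$. Place the groups at distinct integers. Place the remaining $z-m$ agents alone at further distinct integers.

Here $\mathrm{OPT}_z=0$. An outcome has zero cost exactly when it places facilities at all groups except one of size $m$. A mechanism with finite ratio returns such an outcome almost surely. Hence some group $G$ of size $m$ receives a facility with positive probability.

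Now move one member of $G$ by $1/4$. The only zero-cost outcome is the one that omits $G$, and the moved agent has cost at least $3/4$ in it. If she reports her old location, she has cost $1/4$ with positive probability, and otherwise gets the same outcome as when truthful. So she gains by lying. ∎

The obstruction disappears if we allow a failure probability and a larger outlier budget, both independent of $n$.

**Theorem 10.** *Let $k\ge2$, $z\ge1$ and $0<\varepsilon<1$. In every metric space there is a strategyproof mechanism opening at most $k$ facilities with the following property. For every profile and every set $O$ of at most $k$ points, with probability at least $1-\varepsilon$ its output $Y$ satisfies*
$$\mathrm{SC}_{z'}(Y)\le\frac{3C_k}{\varepsilon}\,\mathrm{SC}_z(O),\qquad z'=z+\lfloor4kz/\varepsilon^2\rfloor .$$

*Proof.* Put $\gamma=\varepsilon/(3z)$. Draw the marks, and call an agent a *participant* if her mark is at most $\gamma$. Run the mechanism of Section 2 on the participants. If there are none, open one facility at the report of the earliest agent.

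The set of participants does not depend on the reports. Given this set, the participants' marks are independent and uniform on $(0,\gamma)$. Rule (1) is unchanged when all marks are multiplied by a constant. So, conditionally on the set of participants, the mechanism is either that of Theorem 1 or a random dictatorship. It is therefore strategyproof.

Remove the $z$ agents omitted in $\mathrm{SC}_z(O)$. For the remaining agents, define the clusters and the variables $Z_C$ as in Section 4, so that $S=\mathrm{SC}_z(O)$. Each of the following events has probability at most $\varepsilon/3$.

- A removed agent participates. This has probability at most $z\gamma$.
- The clusters without a participant contain more than $4kz/\varepsilon^2$ agents in total. Since $m(1-\gamma)^m\le 0.4/\gamma$ for all $m$, the expected number of such agents is at most $1.2kz/\varepsilon$, and Markov's inequality applies.
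- $\sum_CZ_C>3C_kS/\varepsilon$. Here we use (4) and Markov's inequality.

Suppose that none of these events occurs. Then all participants lie in the clusters, so $\pi_{k+1}(t)\le\mu$ in the instance of participants. In every cluster that has a participant, the earliest agent participates. The derivation of (3) therefore bounds the cost of that cluster by $Z_C$. Omitting the removed agents and the clusters without a participant proves the claim. ∎

## 7. Open questions

Theorem 1 removes the dependence on the number of agents and on the metric. It leaves the dependence on $k$ open: our ratio is $k^{O(k)}$, and we prove no lower bound that grows with $k$. Can the ratio be made polynomial in $k$, as in the winner-imposing model, or even an absolute constant? Can the running time be made polynomial in both $n$ and $k$?
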